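# Global Chang's Conjecture without huge cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eskew and Hayut showed, from a huge cardinal, that $(\nu^+,\nu)\twoheadrightarrow(\mu^+,\mu)$ can hold for all successor $\nu$ and all infinite $\mu<\nu$. We obtain a stronger conclusion from GCH and one cardinal $\kappa$ that is $\kappa^{++}$-supercompact. We also force $(\aleph_3,\aleph_2)\twoheadrightarrow(\aleph_2,\aleph_1)$ from GCH and a $(+2)$-subcompact cardinal. Finally, we show that under GCH no instance with $\nu$ singular can be added to the global principle.

## 1. Introduction

For infinite cardinals $\mu<\nu$, write $\mathrm{CC}(\nu,\mu)$ for Chang's Conjecture $(\nu^+,\nu)\twoheadrightarrow(\mu^+,\mu)$. It says that for every $f:[\nu^+]^{<\omega}\to\nu$ there is $X\in[\nu^+]^{\mu^+}$ with $|f''[X]^{<\omega}|\le\mu$.

Following [BF, EH1], $\kappa$ is *$(+2)$-subcompact* if for every $P\subseteq H(\kappa^{++})$ there are $\rho<\kappa$, a set $\bar P$, and an elementary embedding
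$$e:(H(\rho^{++}),\in,\bar P)\to(H(\kappa^{++}),\in,P),\qquad \operatorname{crit}(e)=\rho,\quad e(\rho)=\kappa.\tag{1}$$

### Previous results

* Silver obtained $\mathrm{CC}(\aleph_1,\aleph_0)$ from an $\omega_1$-Erdős cardinal. For regular uncountable $\mu$, Kunen's method [Ku] gives $\mathrm{CC}(\mu^+,\mu)$ from a huge cardinal. Foreman [Fo] extended that method to obtain $\mathrm{CC}(\aleph_n,\aleph_m)$ for all $m<n<\omega$.
* The main theorem of Eskew and Hayut [EH1] gives, from a huge cardinal, $\mathrm{CC}(\nu,\mu)$ for all successor $\nu$ and all infinite $\mu<\nu$. It is quoted in [EH2] for all regular $\nu$. That form follows by cutting the model at its first inaccessible.
* From GCH and a $(+2)$-subcompact cardinal, [EH1] obtains $\mathrm{CC}(\mu^{++},\mu)$ for regular $\mu$, for example $(\aleph_4,\aleph_3)\twoheadrightarrow(\aleph_2,\aleph_1)$. That argument needs a gap between the two pairs of cardinals.

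To my knowledge, a huge cardinal has remained the best upper bound both for the global principle and for the single instance $(\aleph_3,\aleph_2)\twoheadrightarrow(\aleph_2,\aleph_1)$. See the introductions of [Ad] and [ES].

### New results

We work with an indestructible form of Chang's Conjecture.

**Definition.** For infinite cardinals $\mu<\nu$, $\mathrm{ICC}(\nu,\mu)$ is the following statement. Let $\mathbb Q$ be a $\mu^+$-closed poset of size at most $\nu$, and let $\dot f$ be a $\mathbb Q$-name for a function $[\nu^+]^{<\omega}\to\nu$. Then there are $q\in\mathbb Q$, $X\in[\nu^+]^{\mu^+}$ and $Z\in[\nu]^{\le\mu}$ such that
$$q\Vdash \dot f''[X]^{<\omega}\subseteq Z.$$

Taking $\mathbb Q$ trivial shows that $\mathrm{ICC}(\nu,\mu)$ implies $\mathrm{CC}(\nu,\mu)$.

**Theorem A.** *Assume GCH and let $\kappa$ be $\kappa^{++}$-supercompact. In some forcing extension, $\kappa$ is inaccessible and $V_\kappa$ is a model of ZFC + GCH in which:*

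1. *$\mathrm{ICC}(\nu,\mu)$, and hence $(\nu^+,\nu)\twoheadrightarrow(\mu^+,\mu)$, holds for every regular $\nu$ and every infinite $\mu<\nu$;*
2. *there is a proper class of inaccessible cardinals.*

GCH can be forced while preserving supercompactness [Me]. So the hypothesis is strictly weaker in consistency strength than one supercompact cardinal, and far weaker than a huge cardinal. The conclusion goes beyond the main theorem of [EH1] by covering inaccessible $\nu$ and by giving indestructibility.

**Theorem B.** *Assume GCH, let $\kappa$ be $(+2)$-subcompact, and let $\mu<\kappa$ be regular. For some $\rho\in(\mu,\kappa)$, the iteration*
$$\mathrm{Col}(\mu,\rho^+)*\dot{\mathrm{Col}}(\rho^{++},\kappa^+)$$
*forces $(\mu^{++},\mu^+)\twoheadrightarrow(\mu^+,\mu)$. Here $\rho^+,\rho^{++},\kappa^+$ are computed in the ground model.*

**Theorem C (ZFC).** *Suppose $\mathrm{CC}(\theta^+,\theta)$ holds for every singular $\theta$. Then $\mathrm{CC}(\nu,\mu)$ fails for every singular strong limit $\nu$ and every infinite $\mu<\nu$.*

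Thus in the model of Theorem A, $\mathrm{CC}(\nu,\mu)$ holds exactly when $\nu$ is regular, and no further instance is compatible with these under GCH. In [EH2], failure was proved when $\operatorname{cf}\nu\le\mu=\mu^{<\operatorname{cf}\nu}$. Theorem C also covers $\mu<\operatorname{cf}\nu$. Taking $\nu=\beth_{\omega_1}$ and $\mu=\omega$ shows that "$\mathrm{CC}(\nu,\mu)$ whenever $\mu<\operatorname{cf}\nu$" is already inconsistent with ZFC.

### Method

A poset of size $\nu$ has a small trace on a Chang structure for $(\nu^+,\nu)$. If the trace is closed under short sequences, then a Levy collapse adds a generic filter for it. A lower bound for that filter is a master condition for the whole structure.

Obtaining master conditions from filters generic over a substructure goes back to Silver and Kunen. The device of reflecting all potential counterexamples at once comes from [Ha] and [EH1]. Term forcing is due to Laver. The use of Radin forcing to reach singular $\mu$ follows [EH1], although we need no interleaved collapses.

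**Conventions.** Posets are nonempty preorders. A poset is $\lambda$-closed if every decreasing sequence of length less than $\lambda$ has a lower bound. We pass to dense subsets when computing sizes, which does not affect closure. $\mathrm{Col}(\mu,\sigma)$ is ${}^{<\mu}\sigma$ ordered by end-extension. We use the standard facts on Easton-support iterations and lifting embeddings from [Cu]. The two other external results we need are stated as Facts 6 and 7.

## 2. Chang structures closed under short sequences

**Definition.** For regular $\sigma<\nu$, $\mathrm{CC}^*(\nu,\sigma)$ is the following statement. For every $F:[\nu^+]^{<\omega}\times{}^{<\sigma}\nu\to\nu$ there are $X\in[\nu^+]^{\sigma^+}$ and $Y\in[\nu]^{\le\sigma}$ such that $F(s,y)\in Y$ for all $s\in[X]^{<\omega}$ and $y\in{}^{<\sigma}Y$.

**Lemma 1.** *Assume GCH and let $\kappa$ be inaccessible. There is $P\subseteq H(\kappa^{++})$ such that $\mathrm{CC}^*(\kappa^+,\rho^+)$ holds whenever there is an embedding as in* (1).

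*Proof.* For each infinite cardinal $\eta<\kappa$ such that $\mathrm{CC}^*(\kappa^+,\eta^+)$ fails, fix a counterexample $F_\eta$. Define
$$F:\kappa\times[\kappa^{++}]^{<\omega}\times H(\kappa^+)\to\kappa^+$$
by $F(\eta,s,y)=F_\eta(s,y)$ when the right side is defined, and $F(\eta,s,y)=0$ otherwise. Let $P$ be the graph of $F$.

Let $e$ be as in (1). Then $\bar P$ is the graph of a function $\bar F:\rho\times[\rho^{++}]^{<\omega}\times H(\rho^+)\to\rho^+$. Put
$$X=e''\rho^{++},\qquad Y=\{e(g)(\rho): g\in{}^{\rho}(\rho^+)\}\subseteq\kappa^+.$$
Then $|X|=\rho^{++}$ and $|Y|\le(\rho^+)^\rho=\rho^+$.

We claim that every $y\in{}^{<\rho^+}Y$ equals $e(h)(\rho)$ for some $h:\rho\to H(\rho^+)$. Choose a set $a\subseteq\rho$, a well-order $w$ of $a$, and functions $g_i\in{}^\rho(\rho^+)$ for $i\in a$, so that $y$ lists the values $e(g_i)(\rho)$ in the order $w$. Let $h(\eta)$ list the values $g_i(\eta)$, for $i\in a\cap\eta$, in the order $w$. Since $e(a)\cap\rho=a$ and $e(w)\cap(\rho\times\rho)=w$, we have $e(h)(\rho)=y$.

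Now let $s\in[X]^{<\omega}$ and $y\in{}^{<\rho^+}Y$. Write $s=e(\bar s)$ and $y=e(h)(\rho)$. Define $g(\eta)=\bar F(\eta,\bar s,h(\eta))$ for $\eta<\rho$. By elementarity,
$$F(\rho,s,y)=e(g)(\rho)\in Y.$$
If $\mathrm{CC}^*(\kappa^+,\rho^+)$ failed, then $X$ and $Y$ would contradict the choice of $F_\rho$. ∎

**Lemma 2.** *Assume GCH and let $j:V\to M$ witness that $\kappa$ is $\kappa^{++}$-supercompact. There is a set $A\subseteq\kappa$ of Mahlo cardinals such that $\kappa\in j(A)$ and $\mathrm{CC}^*(\beta^+,\alpha^+)$ holds for all $\alpha<\beta$ in $A$.*

*Proof.* Let $U=\{B\subseteq\kappa:\kappa\in j(B)\}$, and take $P$ from Lemma 1. By GCH and the closure of $M$, both $P$ and $j\restriction H(\kappa^{++})$ belong to $M$. In $M$, this restriction is an embedding as in (1) for $j(\kappa)$ and $j(P)$, with critical point $\kappa$. By elementarity, $j(P)$ has the property of Lemma 1 in $M$. Hence $M\models\mathrm{CC}^*(j(\kappa)^+,\kappa^+)$, and so
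$$B=\{\alpha<\kappa:\alpha\text{ is Mahlo and }\mathrm{CC}^*(\kappa^+,\alpha^+)\}\in U.$$

For $\alpha\in B$, the statement $\mathrm{CC}^*(\kappa^+,\alpha^+)$ also holds in $M$, by closure. Therefore the set $B_\alpha$ of cardinals $\beta\in(\alpha,\kappa)$ satisfying $\mathrm{CC}^*(\beta^+,\alpha^+)$ is in $U$. Let $A=B\cap\triangle_{\alpha\in B}B_\alpha$. ∎

**Lemma 3.** *Assume $\mathrm{CC}^*(\nu,\sigma)$.*

(a) *Let $|S|=\nu$ and $E:[\nu^+]^{<\omega}\times{}^{<\sigma}S\to[S]^{\le\sigma}$. There are $X\in[\nu^+]^{\sigma^+}$ and $Y\in[S]^{\le\sigma}$ such that $E(s,y)\subseteq Y$ for all $s\in[X]^{<\omega}$ and $y\in{}^{<\sigma}Y$.*

(b) *If $\sigma=\alpha^+=2^\alpha$, then every forcing of size at most $\alpha$ preserves $\mathrm{CC}^*(\nu,\sigma)$.*

*Proof.* (a) We may assume $S=\nu$. Choose functions $F_i$, for $i<\sigma$, with $E(s,y)\subseteq\{F_i(s,y):i<\sigma\}$. Let $\pi:\sigma\times\sigma\to\sigma$ be Gödel's pairing function, so that $\pi(i,l)\ge l$. If $z$ has length $\pi(i,l)$, put $F(s,z)=F_i(s,z\restriction l)$.

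Take $X$ and $Y$ for $F$. The set $Y$ is nonempty, since it contains $F(\emptyset,\emptyset)$. So every $y\in{}^lY$ extends to a sequence from $Y$ of length $\pi(i,l)$. Hence $F_i(s,y)\in Y$ for all $i<\sigma$ and $s\in[X]^{<\omega}$.

(b) Let $\dot F$ name a function as in the definition of $\mathrm{CC}^*$. For $s\in[\nu^+]^{<\omega}$ and $z\in{}^{<\sigma}\nu$, let $E(s,z)$ be the set of all $\xi$ such that some condition forces
$$\exists y\in{}^{<\sigma}\operatorname{ran}(z)\ \ \dot F(s,y)=\xi.$$
In the extension $2^\alpha=\sigma$, so there are at most $\sigma$ such sequences $y$. Since the forcing has size at most $\alpha$, it follows that $|E(s,z)|\le\sigma$.

Take $X$ and $Y$ from (a). In the extension, the range of any $y\in{}^{<\sigma}Y$ is contained in the range of some ground-model $z\in{}^{<\sigma}Y$. Thus $F(s,y)\in E(s,z)\subseteq Y$ for all $s\in[X]^{<\omega}$. ∎

## 3. Indestructibility

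### Term forcing

Suppose that $\nu^{|\mathbb P|}=\nu$ and that $\dot{\mathbb Q}$ is a $\mathbb P$-name for a $\lambda$-closed poset whose underlying set is a subset of $\nu$. Let $\dot f$ be a $\mathbb P*\dot{\mathbb Q}$-name for a function $[\nu^+]^{<\omega}\to\nu$.

Let $S$ be the set of *nice* $\mathbb P$-names for ordinals below $\nu$, that is, names given by a function from a maximal antichain into $\nu$. Then $|S|=\nu$. Let
$$T=\{t\in S:\ \Vdash_{\mathbb P}t\in\dot{\mathbb Q}\},$$
ordered by $t'\le t$ iff $\Vdash_{\mathbb P}t'\le_{\dot{\mathbb Q}}t$. Say that $t\in T$ *reduces $\dot f(s)$ to* $\tau\in S$ if $(1,t)\Vdash\dot f(s)=\tau$. The maximum principle gives the following.

* **(T1)** $T$ is $\lambda$-closed.
* **(T2)** For each $s$, the set of $t\in T$ that reduce $\dot f(s)$ to some member of $S$ is dense and open.
* **(T3)** If $t,u\in T$ and $p\Vdash u\le t$, then there is $t'\le t$ in $T$ with $p\Vdash t'=u$.

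For (T1), take a name for a lower bound. For (T2), take names for an extension deciding $\dot f(s)$ and for the value it decides. For (T3), let $t'$ name $u$ if $p$ is in the generic filter, and $t$ otherwise.

### The key lemma

**Lemma 4.** *Let $\mu\le\sigma<\nu$ be regular, with $\sigma^{<\mu}=\sigma$ and $\nu^\sigma=\nu$. If $\mathrm{CC}^*(\nu,\sigma)$ holds, then $\mathrm{Col}(\mu,\sigma)$ forces $\mathrm{ICC}(\nu,\mu)$.*

*Proof.* The poset $\mathbb P=\mathrm{Col}(\mu,\sigma)$ has size $\sigma$. It makes $(\sigma^+)^V$ the successor of $\mu$ and preserves all larger cardinals. Let $\dot{\mathbb Q}$ and $\dot f$ name an instance of $\mathrm{ICC}(\nu,\mu)$ in the extension. We may assume that the underlying set of $\dot{\mathbb Q}$ is forced to be a subset of $\nu$. Form $S$ and $T$ as above, with $\lambda=\sigma^+$.

*Step 1: a small closed suborder of $T$.* Let $s\in[\nu^+]^{<\omega}$, and let $y$ be a decreasing sequence in $T$ of length less than $\sigma$, possibly empty. By (T1) and (T2), choose a lower bound $t$ of $y$ that reduces $\dot f(s)$ to some $\tau\in S$. Put $E(s,y)=\{t,\tau\}$. For all other $y\in{}^{<\sigma}S$, put $E(s,y)=\emptyset$.

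Take $X$ and $Y$ from Lemma 3(a), and let $T_0=T\cap Y$. Then $T_0$ is nonempty, $\sigma$-closed, and of size at most $\sigma$. For each $s\in[X]^{<\omega}$, the set
$$D_s=\{t\in T_0: t\text{ reduces }\dot f(s)\text{ to a member of }Y\}$$
is dense in $T_0$. All these objects are in $V$.

*Step 2: a sequence meeting every $D_s$.* In $V$, fix a surjection $r:\sigma\to T_0$. Also fix a function $b$ that assigns a lower bound in $T_0$ to each decreasing sequence from $T_0$ of length less than $\mu$.

Let $G\subseteq\mathbb P$ be generic and let $c=\bigcup G:\mu\to\sigma$. For $i<\mu$, define
$$t_i=\begin{cases}r(c(i))&\text{if }r(c(i))\le t_k\text{ for all }k<i,\\ b(\langle t_k:k<i\rangle)&\text{otherwise.}\end{cases}$$
The sequence $\langle t_k:k<i\rangle$ is computed from $c\restriction i\in V$, so it lies in $V$. Hence the recursion is well defined.

Fix $s\in[X]^{<\omega}$. A condition $p\in\mathbb P$ of length $i$ determines $\langle t_k:k<i\rangle$. Choose $\xi<\sigma$ such that $r(\xi)\in D_s$ is a lower bound of this sequence. Then $p^\frown\langle\xi\rangle$ forces $t_i\in D_s$. By genericity, $\langle t_i:i<\mu\rangle$ meets $D_s$.

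*Step 3: the master condition.* In $V[G]$, the sequence $\langle t_i^G:i<\mu\rangle$ is decreasing in the $\mu^+$-closed poset $\dot{\mathbb Q}^G$. Let $q$ be a lower bound, and let $Z=\{\tau^G:\tau\in Y\}$. In $V[G]$ we have $|X|=\mu^+$ and $|Z|\le\mu$.

For each $s\in[X]^{<\omega}$, some $t_i$ reduces $\dot f(s)$ to some $\tau\in Y$. Therefore $q\Vdash\dot f(s)=\tau^G\in Z$. ∎

### Preservation

**Lemma 5.** *Assume $\mathrm{ICC}(\nu,\mu)$.*

(a) *Every $\mu^+$-closed poset of size at most $\nu$ forces $\mathrm{ICC}(|\nu|,\mu)$.*

(b) *Every $\nu^+$-closed poset forces $\mathrm{ICC}(\nu,\mu)$.*

(c) *Suppose $\nu^{|\mathbb P|}=\nu$, $G\subseteq\mathbb P$ is generic, and $(\mu^+)^V$ is a cardinal in $V[G]$. Then $V[G]\models\mathrm{ICC}(\nu,|\mu|)$.*

(d) *$\mathrm{ICC}(\nu,\mu)$ holds in every extension with no new subsets of $\nu^+$.*

Part (c) does not require $\mathbb P$ to be $\mu^+$-c.c. This will let us collapse cardinals after the Radin forcing.

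*Proof.* An instance of $\mathrm{ICC}(\nu,\mu)$ can be presented as a poset $\mathbb Q$ on a subset of $\nu$, together with nice $\mathbb Q$-names $\tau_s$ for the values $\dot f(s)$. This is coded by a subset of $\nu^+$. The relation $q\Vdash\tau_s\in Z$ is absolute, so (d) follows.

(a) Such a poset $\mathbb Q_0$ preserves $\mu$, $\mu^+$ and $\nu^+$. Suppose $q_0$ forces that $\dot{\mathbb Q}_1,\dot f$ is a counterexample to $\mathrm{ICC}(|\nu|,\mu)$. The iteration $(\mathbb Q_0\restriction q_0)*\dot{\mathbb Q}_1$ is $\mu^+$-closed and has a dense subset of size at most $\nu$. Applying $\mathrm{ICC}(\nu,\mu)$ to it gives $(q,\dot q_1)$, $X$ and $Z$ with $(q,\dot q_1)\Vdash\dot f''[X]^{<\omega}\subseteq Z$. This contradicts the choice of $q_0$.

(b) We adapt Foreman's argument for CC [Fo]. Let $\mathbb D$ be $\nu^+$-closed, and suppose $d\in\mathbb D$ forces that $\dot{\mathbb Q},\langle\dot\tau_s\rangle_s$ is a counterexample. Since $\mathbb D$ adds no $\nu$-sequences, the poset and each individual $\tau_s$ are forced to lie in $V$. We may assume that $d$ decides $\dot{\mathbb Q}$ to be $\mathbb Q$, which is then $\mu^+$-closed in $V$.

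Build a decreasing sequence $\langle d_i:i<\nu^+\rangle$ below $d$ such that $d_i$ decides $\dot\tau_s$ for all $s\in[i]^{<\omega}$. The decided values form an instance of $\mathrm{ICC}(\nu,\mu)$ in $V$. Take $q,X,Z$ for that instance. Since $|X|=\mu^+\le\nu$, there is $i<\nu^+$ with $X\subseteq i$. Then $d_i$ forces that $q,X,Z$ work for the supposed counterexample, a contradiction.

(c) We have $|\mathbb P|<\nu$, so $\nu$ and $\nu^+$ are preserved. Suppose the conclusion fails. After restricting $\mathbb P$ below a condition, we may assume it forces that $(\mu^+)^V$ is a cardinal and that $\dot{\mathbb Q},\dot f$ is a counterexample. Form $S$ and $T$, with $\lambda=(\mu^+)^V$. Then $T$ is $\mu^+$-closed and has size at most $\nu$.

By (T2), there is a $T$-name $\dot g$ for a function $[\nu^+]^{<\omega}\to S$ such that, for each $s$, some member of the $T$-generic filter reduces $\dot f(s)$ to $\dot g(s)$. Apply $\mathrm{ICC}(\nu,\mu)$ in $V$ to $T$ and $\dot g$. We get $t\in T$, $X\in[\nu^+]^{\mu^+}$ and $Y\in[S]^{\le\mu}$ with
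$$t\Vdash_T\dot g''[X]^{<\omega}\subseteq Y.$$
So for each $s\in[X]^{<\omega}$, the conditions reducing $\dot f(s)$ to a member of $Y$ are dense below $t$ in $T$.

Let $\dot Z$ be the $\mathbb P$-name for $\{\tau^G:\tau\in Y\}$. Fix $s\in[X]^{<\omega}$ and a condition $(p,u)\le(1,t)$ in $\mathbb P*\dot{\mathbb Q}$, where we may take $u\in T$. By (T3), there is $t'\le t$ with $p\Vdash t'=u$. Choose $t''\le t'$ reducing $\dot f(s)$ to a member of $Y$. Then $(p,t'')\le(p,u)$ and $(p,t'')\Vdash\dot f(s)\in\dot Z$.

Hence $(1,t)\Vdash\dot f''[X]^{<\omega}\subseteq\dot Z$. In $V[G]$ we have $|X|=|\mu|^+$ and $|\dot Z^G|\le|\mu|$. So $t^G,X,\dot Z^G$ work for the supposed counterexample, a contradiction. ∎

**Proof of Theorem B.** Apply $(+2)$-subcompactness to a predicate coding both $\mu$ and the set $P$ of Lemma 1. The ordinal $\mu<\kappa$ is in the range of the resulting embedding, so it is below the critical point $\rho$. Lemma 1 gives $\mathrm{CC}^*(\kappa^+,\rho^+)$.

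By Lemma 4, $\mathrm{Col}(\mu,\rho^+)$ forces $\mathrm{ICC}(\kappa^+,\mu)$. In that extension $\mu^+=(\rho^{++})^V$, and $\mathrm{Col}(\mu^+,\kappa^+)$ is $\mu^+$-closed of size $\kappa^+$. By Lemma 5(a), it forces $\mathrm{ICC}(\mu^+,\mu)$. ∎

## 4. Proof of Theorem A

Assume GCH and let $\lambda=\kappa^{++}$. Let $j:V\to M$ be the ultrapower by a normal fine measure on $\mathcal P_\kappa(\lambda)$. Take $A$ from Lemma 2. We construct forcing extensions $V\subseteq V_1\subseteq V_2\subseteq W$.

### Step 1: preparation

Let $\mathbb P=\mathbb P_{\kappa+1}$ be the Easton-support iteration that forces with $\mathrm{Col}(\alpha,\alpha^+)$ at each $\alpha\in A\cup\{\kappa\}$ and is trivial elsewhere. Let $V_1=V[G*g]$, where $G$ is generic for $\mathbb P_\kappa$ and $g$ is generic for the last stage.

For $\alpha\in A\cup\{\kappa\}$, the poset $\mathbb P_\alpha$ is $\alpha$-c.c. and has size at most $\alpha$. For $\alpha\in A$, the part of the iteration after stage $\alpha$ is closed up to the next member of $A$. By the usual factoring and counting of names, $V_1$ satisfies GCH. Each $\alpha\in A\cup\{\kappa\}$ remains inaccessible, and its successor in $V_1$ is $(\alpha^{++})^V$.

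**Claim 1.** *In $V_1$, $\mathrm{ICC}(\beta,\alpha)$ holds for all $\alpha<\beta$ in $A$.*

*Proof.* By Lemma 3(b), $\mathrm{CC}^*(\beta^+,\alpha^+)$ holds after forcing with $\mathbb P_\alpha$. In that model $(\alpha^+)^{<\alpha}=\alpha^+$ and $(\beta^+)^{\alpha^+}=\beta^+$. By Lemma 4, stage $\alpha$ forces $\mathrm{ICC}(\beta^+,\alpha)$.

In the resulting model, the iteration over the stages in $(\alpha,\beta]$ is $\alpha^+$-closed, has size $\beta^+$, and collapses $\beta^+$ to $\beta$. By Lemma 5(a), it forces $\mathrm{ICC}(\beta,\alpha)$. The remaining stages preserve this by Lemma 5(b). ∎

**Claim 2.** *In $V_1$, $j$ lifts to $j:V_1\to M_1$, where $M_1$ is closed under sequences of length $\lambda=(\kappa^+)^{V_1}$.*

*Proof.* Since $j(A)\cap(\kappa+1)=A\cup\{\kappa\}$, we can write $j(\mathbb P_\kappa)=\mathbb P*\dot{\mathbb T}$. In $V_1$, the model $M[G*g]$ is closed under $\lambda$-sequences, and $\mathbb T$ is $\lambda^+$-closed. The number of dense subsets of $\mathbb T$ in $M[G*g]$ is at most $|j(\lambda)|\le\lambda^\lambda=\lambda^+$. So we can build an $M[G*g]$-generic $K\subseteq\mathbb T$ in $V_1$. Then $j$ lifts to $j:V[G]\to M[G*g*K]$, and the target is still closed under $\lambda$-sequences.

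The sequence $\bigcup j''g$ has length $\kappa$, so it is a condition in $j(\mathrm{Col}(\kappa,\kappa^+))$. In $V_1$ this poset is $\lambda^+$-closed, and it has at most $|j(\lambda)|\le\lambda^+$ dense subsets in $M[G*g*K]$. Build a generic filter containing $\bigcup j''g$ and lift again. The resulting model $M_1\subseteq V_1$ contains all $\lambda$-sequences of ordinals from $V_1$, so it is closed under $\lambda$-sequences. ∎

### Step 2: Radin forcing

We use the following standard properties of Radin forcing, applied to a measure sequence with a repeat point. See [Ra] and [Gi, §5.1].

**Fact 6.** *Let $j:V\to M$ have critical point $\kappa$, with $V_{\kappa+2}\subseteq M$ and ${}^\kappa M\subseteq M$. Let $A\subseteq\kappa$ satisfy $\kappa\in j(A)$. There is a generic extension containing a club $C\subseteq\kappa$, with $C\subseteq A$, such that:*

1. *All cardinals are preserved, and $\kappa$ remains measurable.*
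2. *Let $\delta<\kappa$ be a cardinal. If $C$ has no limit point $\le\delta$, then no subsets of $\delta$ are added. Otherwise, let $\gamma$ be the largest such limit point. Then all subsets of $\delta$ lie in one intermediate extension by a $\gamma^+$-c.c. poset of size at most $2^\gamma$.*

By Claim 2 and GCH, Fact 6 applies in $V_1$. Let $V_2$ be the resulting extension. By item 2 and counting names, GCH holds below $\kappa$ in $V_2$.

Call $\beta\in C$ *isolated* if it is not a limit point of $C$. For isolated $\beta$, all subsets of $\beta^+$ in $V_2$ lie in one extension of $V_1$ by a poset of size less than $\beta$. So $\beta$ remains inaccessible. Moreover, Claim 1 and Lemma 5(c),(d) give
$$V_2\models\mathrm{ICC}(\beta,\alpha)\quad\text{whenever }\alpha<\beta\text{ are in }C\text{ and }\beta\text{ is isolated.}\tag{2}$$

### Step 3: collapsing

Work in $V_2$. Successors are computed there unless indicated otherwise. For $\gamma\in C\cup\{\omega\}$, let $\gamma'$ be the least member of $C$ above $\gamma$, and put
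$$\gamma^*=\begin{cases}\gamma&\text{if }\gamma=\omega\text{ or }\gamma\text{ is a regular limit point of }C,\\ \gamma^+&\text{otherwise.}\end{cases}$$
Also put $\kappa^*=\kappa$.

Let $\mathbb S$ be the Easton-support iteration of length $\kappa$ that forces with $\mathrm{Col}(\gamma^*,\gamma')$ at each stage $\gamma\in C\cup\{\omega\}$. Write $\mathbb S_\gamma$ for the part before stage $\gamma$. Let $W$ be a generic extension of $V_2$ by $\mathbb S$.

The following hold by simultaneous induction along the iteration.

* **(i)** $|\mathbb S_\gamma|\le\gamma^+$ for $\gamma\in C$, and $|\mathbb S_\beta|=\beta$ for isolated $\beta$.
* **(ii)** For isolated $\beta$, the quotient of any longer initial segment of $\mathbb S$ by $\mathbb S_\beta$ is $\beta^+$-closed.
* **(iii)** Every $\gamma^*$, including $\kappa^*$, remains regular.

Items (i) and (ii) are the usual size and closure computations, and they give (iii) for isolated $\gamma$. Suppose $\gamma\le\kappa$ is a limit point of $C$. If $\gamma^*$ ceased to be regular, its new cofinality would be less than $\gamma$, hence less than some isolated $\beta<\gamma$. A forcing of size $\beta$ followed by a $\beta^+$-closed forcing cannot do this.

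**Cardinals in $W$.** The cardinals in each interval $(\gamma^*,\gamma']$ are collapsed. So the infinite regular cardinals of $W$ below $\kappa$ are exactly the $\gamma^*$ for $\gamma\in C\cup\{\omega\}$. The singular cardinals below $\kappa$ are exactly the singular limit points of $C$.

In $W$, the successor of $\gamma^*$ is $(\gamma')^+$, and the successor of a singular limit point $\gamma$ is $\gamma^+$. In particular, for every infinite cardinal $\mu<\kappa$ of $W$,
$$(\mu^+)^W=\alpha^+=\alpha^*\quad\text{for some }\alpha\in C.\tag{3}$$

**GCH below $\kappa$ in $W$.** All subsets of $\gamma^*$ are added by $\mathbb S_{\gamma'}$, so there are at most $(\gamma')^+$ of them. This gives GCH at regular cardinals.

A singular $\gamma<\kappa$ is therefore a strong limit, so $2^\gamma=\gamma^{\operatorname{cf}\gamma}$. Choose an isolated $\beta$ with $\operatorname{cf}\gamma<\beta<\gamma$. Every $\operatorname{cf}\gamma$-sequence of ordinals lies in the extension by $\mathbb S_\beta$, where $2^\gamma=\gamma^+$. So GCH holds at $\gamma$ too.

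It follows that $\kappa$ and all regular limit points of $C$ are inaccessible in $W$. These limit points are unbounded in $\kappa$, because $\kappa$ is measurable in $V_2$.

**Chang's Conjecture in $W$.** Let $\mu<\nu<\kappa$ be infinite cardinals of $W$, with $\nu$ regular. Write $\nu=\gamma^*$ with $\gamma\in C$, and put $\beta=\gamma'$. Take $\alpha$ from (3). Since $\alpha^*\le\gamma^*$, we have $\alpha\le\gamma<\beta$. We follow $\mathrm{ICC}$ through the iteration.

1. By (2), $\mathrm{ICC}(\beta,\alpha)$ holds in $V_2$.
2. The poset $\mathbb S_\gamma$ has size less than the inaccessible $\beta$, and it preserves $\alpha^+$. After $\mathbb S_\gamma$ we already have $|\alpha|=\mu$, because the rest of the iteration is $\gamma^*$-closed. By Lemma 5(c), $\mathrm{ICC}(\beta,\mu)$ holds at this point.
3. Stage $\gamma$ is $\mathrm{Col}(\nu,\beta)$, which is $\mu^+$-closed and has size $\beta$. By Lemma 5(a), it forces $\mathrm{ICC}(\nu,\mu)$.
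4. The rest of the iteration is $\beta^+$-closed, and $\beta^+$ is now the successor of $\nu$. By Lemma 5(b), $\mathrm{ICC}(\nu,\mu)$ holds in $W$.

These statements are absolute between $W$ and $(V_\kappa)^W$. This proves Theorem A. ∎

## 5. Proof of Theorem C

Let $\nu$ be singular. Recall that a scale $\langle f_\xi:\xi<\nu^+\rangle$ for $\nu$ consists of functions from $\operatorname{cf}\nu$ to $\nu$. We use goodness in the following standard form. The scale is *good* if, whenever $\zeta<\nu^+$ and $\operatorname{cf}\zeta>\operatorname{cf}\nu$, every unbounded subset of $\zeta$ has an unbounded subset $B$ such that $\langle f_\xi(i):\xi\in B\rangle$ is strictly increasing for all sufficiently large $i<\operatorname{cf}\nu$.

**Fact 7** (Eskew–Hayut [EH2, §2]). *If $\nu$ is singular, $\lambda>\nu$ is regular, and $\mathrm{CC}(\lambda,\nu)$ holds, then $\nu$ carries a better scale, and in particular a good scale.*

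Under the hypothesis of Theorem C, every singular cardinal therefore carries a good scale. Suppose that $\mathrm{CC}(\bar\nu,\mu)$ holds for some singular strong limit $\bar\nu>\mu$. Fix a sufficiently large regular $\chi$. Call a pair $(\nu,N)$ *bad* if:

* $\nu$ is a singular strong limit and $\mu<\nu\le\bar\nu$;
* $N\prec H(\chi)$ and $\mu,\nu\in N$;
* $|N\cap\nu|\le\mu<|N\cap\nu^+|$.

Applying $\mathrm{CC}(\bar\nu,\mu)$ to Skolem functions for $H(\chi)$ gives a bad pair. Choose a bad pair $(\nu,N)$ with $\nu$ least, and let $\tau=\operatorname{cf}\nu$. For each $\xi\in N\cap\nu^+$, the model $N$ contains an injection of $\xi$ into $\nu$, so $|N\cap\xi|\le\mu$. Hence $N\cap\nu^+$ has order type $\mu^+$.

**Case 1: $N\cap\tau$ is cofinal in $\tau$.** This case is the known argument that good scales refute Chang's Conjecture (see [EH2, §2]). We have $\tau\le\mu$. The ordinal $\zeta=\sup(N\cap\nu^+)$ is below $\nu^+$ and has cofinality $\mu^+>\tau$.

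Take a good scale $\langle f_\xi:\xi<\nu^+\rangle\in N$. There are an unbounded $B\subseteq N\cap\zeta$ and an $i\in N\cap\tau$ such that the values $f_\xi(i)$, for $\xi\in B$, are distinct. These are $\mu^+$ elements of $N\cap\nu$, a contradiction.

**Case 2: $\delta=\sup(N\cap\tau)<\tau$.** Choose in $N$ a continuous increasing sequence of cardinals $\langle\nu_i:i<\tau\rangle$ cofinal in $\nu$, with $\nu_0>\max(\mu,\tau)$ and $2^{\nu_i}<\nu_{i+1}$. Since $\delta$ is a limit ordinal, $\theta=\nu_\delta$ is a singular strong limit with $\mu<\theta<\nu$. Let
$$N'=\{g(\delta):g\in N\text{ is a function with domain }\tau\}.$$
By the Tarski–Vaught test, $N\cup\{\delta\}\subseteq N'\prec H(\chi)$. In particular $\theta\in N'$.

For $i\in N\cap\tau$, every element of $N'\cap\nu_i$ is $g(\delta)$ for some $g\in N\cap{}^\tau\nu_i$. Since $\nu_i^\tau<\nu$, there are at most $|N\cap\nu|\le\mu$ such functions $g$. Taking the union over $i\in N\cap\tau$ gives $|N'\cap\theta|\le\mu$.

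Any family $\{k_\eta:\eta<\nu\}\subseteq\prod_{i<\tau}\nu_i^+$ is eventually dominated by the function $i\mapsto\sup_{\eta<\nu_i}(k_\eta(i)+1)$, which lies in the same product. So this product contains a sequence $\langle h_\xi:\xi<\nu^+\rangle$ that is strictly increasing modulo bounded sets. Choose such a sequence in $N$.

For $\xi<\xi'$ in $N\cap\nu^+$, the least point from which $h_{\xi'}$ dominates $h_\xi$ belongs to $N$, so it is below $\delta$. Therefore
$$h_\xi(\delta)<h_{\xi'}(\delta)<\theta^+.$$
These values belong to $N'$, so $|N'\cap\theta^+|>\mu$. Thus $(\theta,N')$ is bad, contradicting the minimality of $\nu$. ∎

## References

* **[Ad]** D. Adolf, *Some basic thoughts on the cofinalities of Chang structures with an application to forcing*, arXiv:2003.11215.
* **[BF]** A. Brooke-Taylor and S.-D. Friedman, *Subcompact cardinals, squares, and stationary reflection*, Israel J. Math. 197 (2013).
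* **[Cu]** J. Cummings, *Iterated forcing and elementary embeddings*, in Handbook of Set Theory, Springer, 2010.
* **[EH1]** M. Eskew and Y. Hayut, *On the consistency of local and global versions of Chang's Conjecture*, Trans. Amer. Math. Soc. 370 (2018), 2879–2905; erratum, 374 (2021), 753. arXiv:1607.04904.
* **[EH2]** M. Eskew and Y. Hayut, *Global Chang's Conjecture and singular cardinals*, Eur. J. Math. 7 (2021). arXiv:1812.11768.
* **[ES]** M. Eskew and M. Shioya, *Chang's Conjectures and Easton collapses*, arXiv:2402.09917.
* **[Fo]** M. Foreman, *More saturated ideals*, in Cabal Seminar 79–81, Lecture Notes in Math. 1019, Springer, 1983.
* **[Gi]** M. Gitik, *Prikry-type forcings*, in Handbook of Set Theory, Springer, 2010.
* **[Ha]** Y. Hayut, *Magidor–Malitz reflection*, Arch. Math. Logic 56 (2017). arXiv:1512.09299.
* **[Ku]** K. Kunen, *Saturated ideals*, J. Symbolic Logic 43 (1978), 65–76.
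* **[Me]** T. K. Menas, *Consistency results concerning supercompactness*, Trans. Amer. Math. Soc. 223 (1976).
* **[Ra]** L. B. Radin, *Adding closed cofinal sequences to large cardinals*, Ann. Math. Logic 22 (1982).
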